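\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pv}{\operatorname{pv}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{mpropo}[theorem]{Main Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A positive identity for the Riesz transform]{A positive identity for the
Riesz transform and the theorem of D\k{a}browski and Tolsa}
\author{Claude}
\date{Autonomous unpublished manuscript}


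\begin{abstract}
We give a short proof of the theorem of D\k{a}browski and Tolsa, according to which
the $n$-dimensional Riesz transform of a measure $\mu$ in $\R^{n+1}$ with
$\mu(B(x,r))\leq r^n$ controls its flatness:
$$\int\!\!\int_0^\infty \beta_{2,\mu}(x,r)^2\,\frac{\mu(B(x,r))}{r^n}\,\frac{dr}r\,d\mu(x)
\lesssim \|\RR\mu\|_{L^2(\mu)}^2+\|\mu\|.$$
The proof rests on an exact identity. For a mollified measure $\nu$, it writes
$\|\RR\nu\|_{L^2(\nu)}^2$ as the integral of the squared first order Taylor remainder of
the Newtonian potential of $\nu$ against a positive weight. Only calculus and basic
measure theory are used. In particular, the codimension one theorem of Nazarov, Tolsa,
and Volberg, which is an ingredient of the original proof, is obtained as a consequence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\geq1$ and let $K(x)=x/|x|^{n+1}$ be the $n$-dimensional Riesz kernel in
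$\R^{n+1}$. The Riesz transform of a Radon measure $\mu$ and its truncations are
$$\RR\mu(x)=\int K(x-y)\,d\mu(y),\qquad
\RR_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y),$$
provided that the integrals converge. As usual,
$$\RR_*\mu(x)=\sup_{\ve>0}|\RR_\ve\mu(x)|,\qquad
\pv\RR\mu(x)=\lim_{\ve\to0}\RR_\ve\mu(x).$$
By $\|\RR_\mu\|_{L^2(\mu)\to L^2(\mu)}$ we mean the supremum over $\ve>0$ of the norms in
$L^2(\mu)$ of the operators $f\mapsto\RR_\ve(f\mu)$.

The subject of this paper is the geometric information carried by the $L^2(\mu)$ norm of
$\RR\mu$. For $n=1$ this information can be read from the identity of Melnikov \cite{Me}
and Melnikov and Verdera \cite{MV}, in which the symmetrization of the Cauchy kernel
produces the square of the Menger curvature. For $n\geq2$ the symmetrized kernel changes
sign, see Farag \cite{Fa}, and progress has come from variational arguments based on the
maximum principle. They were introduced by Eiderman, Nazarov, and Volberg \cite{ENV}, and
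they led Nazarov, Tolsa, and Volberg \cite{NToV} to the solution of the David--Semmes
problem for AD-regular measures in codimension one. General measures were treated by
D\k{a}browski and Tolsa \cite{DT}. See \cite{To} for a survey. A solution of the
David--Semmes problem in the remaining codimensions has recently been given in the
preprint \cite{Op}. That result also concerns AD-regular measures.

To state the theorem of \cite{DT} we need two coefficients. For an open ball $B=B(x,r)$,
put
$$\theta_\mu(x,r)=\frac{\mu(B)}{r^n},\qquad
\beta_{2,\mu}(x,r)^2=\inf_L\frac1{r^{n+2}}\int_B\dist(y,L)^2\,d\mu(y),$$
where $L$ ranges over the affine hyperplanes of $\R^{n+1}$. Our purpose is to give a short
and self-contained proof of the following result, which is Theorem 1.1 of \cite{DT}.

\begin{theorem}[D\k{a}browski, Tolsa]\label{teo1}
Suppose that a Radon measure $\mu$ in $\R^{n+1}$ satisfies
\begin{equation}\label{eqgrowth}
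\mu(B(x,r))\leq\theta_0\,r^n\quad\mbox{ for $x\in\supp\mu$, $r>0$,}
\end{equation}
and that $\RR_*\mu\in L^1(\mu)$. Then, with $C$ depending only on $n$,
\begin{equation}\label{eqmain}
\int\!\!\int_0^\infty\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
\leq C\,\big(\|\pv\RR\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\big).
\end{equation}
\end{theorem}

As explained in \cite{DT}, the principal values exist $\mu$-a.e.\ under these hypotheses.
We will not rely on this deep fact. We prove \eqref{eqmain} with the function
$\limsup_{\ve\to0}|\RR_\ve\mu|$ on the right hand side, and this equals $|\pv\RR\mu|$
wherever the latter is defined.

The case $n=1$ of Theorem \ref{teo1} is due to Azzam and Tolsa \cite{AT}. For $n\geq2$, the
only earlier proof that we know is the one in \cite{DT}, which merges two preprints from
2021. It uses a refined David--Mattila lattice, several corona decompositions, a
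variational argument, a non-homogeneous $Tb$ theorem, and the main results of \cite{NToV}
and \cite{DS}. None of these tools is needed here.

The same argument yields an estimate for each single truncation.

\begin{theorem}\label{teo2}
If $\mu$ is a finite Radon measure in $\R^{n+1}$ satisfying \eqref{eqgrowth}, then for
every $\ve>0$,
$$\int\!\!\int_\ve^\infty\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
\leq C\,\big(\|\RR_\ve\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\big),$$
with $C$ depending only on $n$.
\end{theorem}

Let $B$ be a ball with radius $r(B)$. The measures $\mu$ and $\mu|_{2B}$ have the same
coefficients at $(x,r)$ when $x\in B$ and $r\leq r(B)$. So, applying Theorem \ref{teo2} to
$\mu|_{2B}$ and letting $\ve\to0$, we get a Carleson condition.\footnote{In \cite{DT} this
condition is written with $\mu(B)$ in place of $\mu(2B)$. If all balls are admitted, some
enlargement is necessary. For arc length on the graph $x_2=-|x_1|$ in $\R^2$ and
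$B=B((0,1-\delta),1)$, with $\delta$ small, the double integral is at least
$c\,\delta\log(1/\delta)$, whereas $\mu(B)\approx\delta$.}

\begin{coro}\label{coro1}
If $\mu$ satisfies \eqref{eqgrowth}, then for every ball $B\subset\R^{n+1}$,
$$\int_B\int_0^{r(B)}\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
\leq C\,\big(\|\RR_\mu\|_{L^2(\mu)\to L^2(\mu)}^2+\theta_0^2\big)\,\mu(2B).$$
\end{coro}

Suppose that $\RR_\mu$ is bounded and that $\mu$ is AD-regular, which means that
$\theta_\mu(x,r)\approx1$ for $x\in\supp\mu$ and $0<r\leq\diam(\supp\mu)$. The corollary then
says that $\beta_{2,\mu}(x,r)^2\,\frac{dr}r\,d\mu(x)$ is a Carleson measure. By David and
Semmes \cite{DS}, this is equivalent to the uniform $n$-rectifiability of $\mu$. Thus we
also obtain a new proof of the main theorem of \cite{NToV}.

The estimate opposite to \eqref{eqmain}, which bounds $\|\pv\RR\mu\|_{L^2(\mu)}^2$ by a
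multiple of the double integral plus $\theta_0^2\|\mu\|$, predates \cite{DT}. It was proved
by Azzam and Tolsa \cite{AT} for $n=1$ and by Girela-Sarri\'on \cite{Gi} for all $n$, and we
do not reprove it. From the two estimates and other earlier results, D\k{a}browski and Tolsa
derive the geometric description of the removable sets for Lipschitz harmonic functions
and their bilipschitz invariance. We refer to \cite[Section 1]{DT} for these deductions.

\subsection{Sketch of the proof}

We replace $\mu$ by a mollification $\nu$. Let $u$ be the Newtonian potential of $\nu$,
normalized so that $\nabla u=\RR\nu$, and consider the energy
$$\EE(\nu)=\int\!\!\int_{\R^{n+1}}
\frac{\big(u(x)-u(y)-\nabla u(y)\cdot(x-y)\big)^2}{|x-y|^{n+3}}\,dy\,d\nu(x).$$
Note that $x$ is integrated against $\nu$, while the base point $y$ of the Taylor expansion
is integrated against Lebesgue measure. In Section \ref{sec2} we reduce both theorems to
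two propositions about this energy.

The first one, proved in Section \ref{sec3}, is the identity
$$\EE(\nu)=\frac{\HH^n(\bS^n)}{n+1}\,\|\RR\nu\|_{L^2(\nu)}^2.$$
It takes the place of the curvature identity of \cite{Me} and \cite{MV}. There is no
conflict with \cite{Fa}, since the positivity comes from squaring an expression which is
linear in $\nu$, and not from the sign of a three point kernel. For fixed $x$ we perform
the Rellich--Pohozaev type computation behind the monotonicity formula of Weiss \cite{We}
(see also \cite[Chapter 9]{Ve}). As $u$ does not solve any free boundary problem, a term
involving $\Delta u$ is left over. The main observation of this paper is that, after
integration in the center $x$ with respect to $\nu$, one part of that term cancels by
antisymmetry and the other part becomes $\|\RR\nu\|_{L^2(\nu)}^2$.

The second proposition, proved in Section \ref{sec4}, bounds the double integral in
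\eqref{eqmain}, for $\nu$, by $\EE(\nu)$. If two Taylor polynomials of degree one are both
close to $u$ in $L^2(\nu|_B)$, then $\nu|_B$ lies near the hyperplane where they agree,
provided that their gradients are far apart. By Gauss' theorem, the gradients at antipodal
points of a sphere around $B$ differ on average by at least a multiple of the density of
$\nu$ in $B$. This produces exactly the weight $\theta_\nu$, and so no stopping time on the
density is required. The idea of bounding $\beta_2$ coefficients by the averaged defect in
a monotonicity formula is due to Naber and Valtorta \cite{NV}, and Edelen and Engelstein
\cite{EE} applied it to the Weiss energy. Our Lemma \ref{lemball} is an elementary estimate
of this type.

\medskip
Below, $a\lesssim b$ means that $a\leq Cb$. Unless indicated otherwise, $C$ depends only on
$n$ and on a mollifier which is fixed once for each $n$. We write $\sigma$ for the surface
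measure on the unit sphere $\bS^n\subset\R^{n+1}$, and $\omega_n=\sigma(\bS^n)$.

% *****************************************************************************

\section{The approximating measure \texorpdfstring{$\nu$}{nu} and the Main Propositions}
\label{sec2}

\subsection{The measure \texorpdfstring{$\nu$}{nu}, its potential, and its energy}
\label{subsec21}

Fix a radial function $\vphi\in C_c^\infty(B(0,1))$ with $\vphi\geq0$ and $\int\vphi=1$, and
set $\vphi_\ve(x)=\ve^{-n-1}\vphi(x/\ve)$. Given a finite Radon measure $\mu$ and $\ve>0$, we
define
$$d\nu=(\vphi_\ve*\mu)\,dx,\qquad K_\ve=K*\vphi_\ve.$$
This notation is kept until the end of the paper. The density of $\nu$ is bounded and
integrable, and therefore
\begin{equation}\label{eqabs}
\sup_{x\in\R^{n+1}}\int\frac{d\nu(y)}{|x-y|^n}<\infty.
\end{equation}
So $\RR\nu$ is defined everywhere, and $\RR\nu=K_\ve*\mu$ by Fubini.

Recall that $K=\nabla\Phi$ and $\Delta\Phi=\omega_n\delta_0$, where $\Phi(x)=\log|x|$ if $n=1$
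and $\Phi(x)=|x|^{1-n}/(1-n)$ if $n\geq2$. Hence $K_\ve$ is the gradient of a smooth radial
function whose Laplacian is $\omega_n\vphi_\ve$. The divergence theorem gives Newton's formula
\begin{equation}\label{eqnewton}
K_\ve(x)=K(x)\int_{B(0,|x|)}\vphi_\ve(y)\,dy\qquad\mbox{for $x\neq0$.}
\end{equation}
In particular, $K_\ve$ is odd and agrees with $K$ outside $B(0,\ve)$. Since
$K_\ve(x)=\ve^{-n}K_1(x/\ve)$, it follows that
\begin{equation}\label{eqkernel}
|\nabla^jK_\ve(x)|\leq\frac{C_j}{(\ve+|x|)^{n+j}}\qquad\mbox{for $j\geq0$.}
\end{equation}
Thus the vector field $\RR\nu=K_\ve*\mu$ is smooth, bounded, and curl free, and its divergence
is $\omega_n\,\vphi_\ve*\mu$. By dominated convergence, it tends to $0$ at infinity.
Consequently there is $u\in C^\infty(\R^{n+1})$, unique up to an additive constant, such that
\begin{equation}\label{equ}
\nabla u=\RR\nu,\qquad \Delta u\,dx=\omega_n\,d\nu,\qquad
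\lim_{|x|\to\infty}\nabla u(x)=0.
\end{equation}
We denote
$$T(x,y)=u(x)-u(y)-\nabla u(y)\cdot(x-y),\qquad
\EE(\nu)=\int\!\!\int_{\R^{n+1}}\frac{T(x,y)^2}{|x-y|^{n+3}}\,dy\,d\nu(x).$$

\subsection{Transference between \texorpdfstring{$\mu$ and $\nu$}{mu and nu}}

The next two lemmas compare each side of \eqref{eqmain} with its counterpart for $\nu$.

\begin{lemma}\label{lembeta}
We have
$$\int\!\!\int_\ve^\infty\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
\leq3^{2n+2}\int\!\!\int_0^\infty\beta_{2,\nu}(z,r)^2\,\theta_\nu(z,r)\,\frac{dr}r\,d\nu(z).$$
\end{lemma}

\begin{proof}
Let $r\geq\ve$ and $|x-z|<\ve$. If $h\geq0$ is convex, then $h\leq h*\vphi_\ve$ by Jensen's
inequality, because $\vphi_\ve$ is even. Hence
$$\int_{B(x,r)}h\,d\mu\leq\int_{B(x,r)}h*\vphi_\ve\,d\mu
\leq\int_{B(x,r+\ve)}h\,d\nu\leq\int_{B(z,3r)}h\,d\nu.$$
We use this with $h=1$ and with $h=\dist(\cdot,L)^2$ for every hyperplane $L$, and we find
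$$\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\leq3^{2n+2}\,\beta_{2,\nu}(z,3r)^2\,\theta_\nu(z,3r).$$
It remains to integrate against $\vphi_\ve(z-x)\,dz\,d\mu(x)$, and then against $dr/r$ on
$(\ve,\infty)$.
\end{proof}

The following lemma is the only place where the growth condition enters. Its proof uses the
standard symmetrization of an odd kernel against a Lipschitz function (see \cite{MaV}, for
instance).

\begin{lemma}\label{lemriesz}
Suppose that $\mu$ satisfies \eqref{eqgrowth}. Then
\begin{equation}\label{eqtransfer}
\|\RR\nu\|_{L^2(\nu)}^2\leq2\,\|F\|_{L^2(\mu)}^2+C\,\theta_0^2\,\|\mu\|
\end{equation}
holds with $F=|\RR_\ve\mu|$. If $\RR_*\mu\in L^1(\mu)$, it also holds with
$F=\limsup_{\delta\to0}|\RR_\delta\mu|$.
\end{lemma}

\begin{proof}
By \eqref{eqgrowth}, $\mu(B(x,r))\leq2^n\theta_0\,r^n$ for every $x\in\R^{n+1}$ and $r>0$. A
decomposition into dyadic annuli then gives
\begin{equation}\label{eqannuli}
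\int_{0<|x-y|\leq\ve}\frac{d\mu(y)}{|x-y|^{n-1}}\lesssim\theta_0\,\ve,\qquad
\int\frac{d\mu(y)}{(\ve+|x-y|)^{n+1}}\lesssim\frac{\theta_0}\ve.
\end{equation}
Write $g=\RR\nu=K_\ve*\mu$. This function is bounded, and
$\|\nabla g\|_\infty\lesssim\theta_0/\ve$ by \eqref{eqkernel} and \eqref{eqannuli}.

For $0<\delta\leq\ve$ we have $g-\RR_\delta\mu=k*\mu$, where
$k=K_\ve-K\chi_{\{|x|>\delta\}}$. By \eqref{eqnewton}, the kernel $k$ is odd and bounded,
it vanishes for $|x|>\ve$, and $|k(x)|\leq|x|^{-n}$. Therefore,
\begin{align*}
\bigg|\int g\cdot(g-\RR_\delta\mu)\,d\mu\bigg|
&=\frac12\,\bigg|\iint k(x-y)\cdot\big(g(x)-g(y)\big)\,d\mu(y)\,d\mu(x)\bigg|\\
&\lesssim\frac{\theta_0}\ve\iint_{0<|x-y|\leq\ve}\frac{d\mu(y)\,d\mu(x)}{|x-y|^{n-1}}
\lesssim\theta_0^2\,\|\mu\|.
\end{align*}
It follows that
$$\int|g|^2\,d\mu\leq\int|g|\,|\RR_\delta\mu|\,d\mu+C\,\theta_0^2\,\|\mu\|.$$
For the first choice of $F$ we take $\delta=\ve$. For the second one we let $\delta\to0$ along
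a sequence and apply the reverse Fatou lemma, with the integrable majorant
$\|g\|_\infty\,\RR_*\mu$. In both cases,
$$\int|g|^2\,d\mu\leq\int|g|\,F\,d\mu+C\,\theta_0^2\,\|\mu\|
\leq\frac12\int|g|^2\,d\mu+\frac12\int F^2\,d\mu+C\,\theta_0^2\,\|\mu\|.$$
As $\int|g|^2\,d\mu$ is finite, we get
$\|g\|_{L^2(\mu)}^2\leq\|F\|_{L^2(\mu)}^2+C\theta_0^2\|\mu\|$. Finally,
$|g(z)|\leq|g(x)|+C\theta_0$ when $|x-z|<\ve$, and so
$$\int|g|^2\,d\nu=\iint|g(z)|^2\,\vphi_\ve(z-x)\,dz\,d\mu(x)
\leq2\int|g|^2\,d\mu+C\,\theta_0^2\,\|\mu\|.$$
This proves \eqref{eqtransfer}.
\end{proof}

\subsection{The Main Propositions and the proof of Theorems \ref{teo1} and \ref{teo2}}

In the two statements below, $\nu$ is the measure associated in Section \ref{subsec21} with
an arbitrary finite Radon measure $\mu$ and an arbitrary $\ve>0$.

\begin{mpropo}[First Main Proposition]\label{propo1}
We have
$$\EE(\nu)=\frac{\omega_n}{n+1}\,\|\RR\nu\|_{L^2(\nu)}^2.$$
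\end{mpropo}

\begin{mpropo}[Second Main Proposition]\label{propo2}
With $C$ depending only on $n$, we have
$$\int\!\!\int_0^\infty\beta_{2,\nu}(z,r)^2\,\theta_\nu(z,r)\,\frac{dr}r\,d\nu(z)
\leq C\,\EE(\nu).$$
\end{mpropo}

\begin{proof}[Proof of Theorems \ref{teo1} and \ref{teo2}]
We may assume that $\mu$ is finite, since otherwise the right hand side of \eqref{eqmain} is
infinite. Applying in turn Lemma \ref{lembeta}, Main Propositions \ref{propo2} and
\ref{propo1}, and Lemma \ref{lemriesz}, we obtain
$$\int\!\!\int_\ve^\infty\beta_{2,\mu}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
\lesssim\EE(\nu)\lesssim\|\RR\nu\|_{L^2(\nu)}^2
\lesssim\|F\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|.$$
With $F=|\RR_\ve\mu|$, this is Theorem \ref{teo2}. If $\RR_*\mu\in L^1(\mu)$, we take
$F=\limsup_{\delta\to0}|\RR_\delta\mu|$. Then the right hand side does not depend on $\ve$,
and Theorem \ref{teo1} follows by monotone convergence as $\ve\to0$.
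\end{proof}

% *****************************************************************************

\section{The proof of the First Main Proposition}\label{sec3}

We begin with an identity for a fixed center $x$. It is a form of the computation of Weiss
\cite{We} in which the term containing $\Delta u$ is retained.

\begin{lemma}\label{lemweiss}
For every $x\in\R^{n+1}$,
\begin{equation}\label{eqweiss}
(n+1)\int_{\R^{n+1}}\frac{T(x,y)^2}{|x-y|^{n+3}}\,dy
=\omega_n\int\frac{T(x,y)}{|x-y|^{n+1}}\,d\nu(y).
\end{equation}
\end{lemma}

\begin{proof}
Since $|T(x,y)|\leq2\|\nabla u\|_\infty|x-y|$, the integral on the right converges absolutely,
by \eqref{eqabs}. After a translation and the subtraction of a constant from $u$, we may
suppose that $x=0$ and $u(0)=0$. Write $y=e^t\xi$, with $t\in\R$ and $\xi\in\bS^n$, and define
$f$ by
$$u(e^t\xi)=e^tf(t,\xi).$$
Let $\nabla_S$ and $\Delta_S$ be the gradient and the Laplacian on $\bS^n$. In these
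coordinates, $dy=e^{(n+1)t}\,d\sigma\,dt$ and
$\Delta=e^{-2t}\big(\partial_t^2+(n-1)\partial_t+\Delta_S\big)$. Hence
\begin{align*}
T(0,y)&=y\cdot\nabla u(y)-u(y)=e^tf_t,\\
\Delta u(y)&=e^{-t}\big(f_{tt}+(n+1)f_t+nf+\Delta_Sf\big),
\end{align*}
and therefore
\begin{align*}
\frac{T(0,y)^2}{|y|^{n+3}}\,dy&=f_t^2\,d\sigma\,dt,\\
\frac{T(0,y)\,\Delta u(y)}{|y|^{n+1}}\,dy
&=\Big((n+1)f_t^2+f_t\,\big(f_{tt}+nf+\Delta_Sf\big)\Big)\,d\sigma\,dt.
\end{align*}
Consider the function
$$H(t)=\frac12\int_{\bS^n}\big(f_t^2+nf^2-|\nabla_Sf|^2\big)\,d\sigma.$$
An integration by parts on the sphere shows that
$$H'(t)=\int_{\bS^n}f_t\,\big(f_{tt}+nf+\Delta_Sf\big)\,d\sigma.$$
So, for $a<b$ and $A=\{e^a<|y|<e^b\}$, using \eqref{equ} we get
\begin{equation}\label{eqab}
\omega_n\int_A\frac{T(0,y)}{|y|^{n+1}}\,d\nu(y)
=(n+1)\int_A\frac{T(0,y)^2}{|y|^{n+3}}\,dy+H(b)-H(a).
\end{equation}

We claim that $H(t)\to0$ as $t\to\pm\infty$. Indeed,
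$$f(t,\xi)=\int_0^1\xi\cdot\nabla u(se^t\xi)\,ds,\qquad
f_t(t,\xi)=\xi\cdot\nabla u(e^t\xi)-f(t,\xi),$$
and $\nabla_Sf(t,\xi)$ is the component of $\nabla u(e^t\xi)$ orthogonal to $\xi$. These three
functions are uniformly bounded, so we may pass to the limit inside the integral that defines
$H$. When $t\to+\infty$ they all tend to $0$, by \eqref{equ}. When $t\to-\infty$, writing
$p=\nabla u(0)$, we have
$$f\to p\cdot\xi,\qquad f_t\to0,\qquad|\nabla_Sf|^2\to|p|^2-(p\cdot\xi)^2.$$
Since the mean of $(p\cdot\xi)^2$ over $\bS^n$ is $|p|^2/(n+1)$,
$$\lim_{t\to-\infty}H(t)=\frac12\int_{\bS^n}\big((n+1)(p\cdot\xi)^2-|p|^2\big)\,d\sigma(\xi)=0.$$
This proves the claim. Now let $a\to-\infty$ and $b\to+\infty$ in \eqref{eqab}. Dominated
convergence on the left and monotone convergence on the right yield \eqref{eqweiss}.
\end{proof}

\begin{proof}[Proof of Main Proposition \ref{propo1}]
By the definitions of $T$ and $K$,
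$$\frac{T(x,y)}{|x-y|^{n+1}}=\frac{u(x)-u(y)}{|x-y|^{n+1}}+\nabla u(y)\cdot K(y-x).$$
Each term on the right is at most $\|\nabla u\|_\infty|x-y|^{-n}$ in absolute value, so it is
integrable with respect to $\nu\times\nu$, by \eqref{eqabs}. The first term changes sign when
$x$ and $y$ are interchanged, and thus its integral is zero. Integrating \eqref{eqweiss} with
respect to $d\nu(x)$ and recalling that $\nabla u=\RR\nu$, we conclude that
\[
(n+1)\,\EE(\nu)=\omega_n\int\nabla u(y)\cdot\bigg(\int K(y-x)\,d\nu(x)\bigg)\,d\nu(y)
=\omega_n\int|\RR\nu|^2\,d\nu.\qedhere
\]
\end{proof}

% *****************************************************************************

\section{The proof of the Second Main Proposition}\label{sec4}

For $x\in\R^{n+1}$ and $r>0$, let
$$e(x,r)=\int_{r<|x-y|<4r}\frac{T(x,y)^2}{|x-y|^{n+3}}\,dy$$
be the part of the energy at the point $x$ and the scale $r$. By Fubini,
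\begin{equation}\label{eqscales}
\int\!\!\int_0^\infty e(x,r)\,\frac{dr}r\,d\nu(x)=(\log4)\,\EE(\nu).
\end{equation}
We first estimate the contribution of a single ball.

\begin{lemma}\label{lemball}
For every ball $B=B(z,r)$,
$$\beta_{2,\nu}(z,r)^2\,\theta_\nu(z,r)\,\nu(B)\lesssim\int_Be(x,r)\,d\nu(x).$$
\end{lemma}

\begin{proof}
We may assume that $z=0$. For a fixed $y$, consider the function
$$x\longmapsto T(x,-y)-T(x,y).$$
The terms $u(x)$ cancel, so this function is affine, and its gradient is
$$v(y)=\nabla u(y)-\nabla u(-y).$$
If $v(y)\neq0$, its zero set is a hyperplane $L_y$ and its absolute value equals
$|v(y)|\dist(x,L_y)$. Using $L_y$ as a competitor in the definition of $\beta_{2,\nu}$, we get
$$r^{n+2}\,\beta_{2,\nu}(0,r)^2\,|v(y)|^2\leq2\int_B\big(T(x,y)^2+T(x,-y)^2\big)\,d\nu(x).$$
This is also true, trivially, if $v(y)=0$. We integrate in $y$ over the symmetric annulus
$A=\{2r<|y|<3r\}$. Since $r<|x-y|<4r$ for $x\in B$ and $y\in A$, we obtain
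\begin{equation}\label{equpper}
\beta_{2,\nu}(0,r)^2\,\frac1r\int_A|v|^2\,dy
\leq\frac4{r^{n+3}}\int_B\int_AT(x,y)^2\,dy\,d\nu(x)\lesssim\int_Be(x,r)\,d\nu(x).
\end{equation}

Next we bound $v$ from below in mean. For $2r<s<3r$, the change of variables $y\mapsto-y$,
the divergence theorem, and \eqref{equ} give
$$\int_{|y|=s}v(y)\cdot\frac ys\,d\HH^n(y)=2\int_{|y|=s}\nabla u(y)\cdot\frac ys\,d\HH^n(y)
=2\,\omega_n\,\nu(B(0,s))\geq2\,\omega_n\,\nu(B).$$
By Cauchy--Schwarz,
$$\int_{|y|=s}|v|^2\,d\HH^n\geq\frac{4\,\omega_n\,\nu(B)^2}{s^n}
\geq\frac{4\,\omega_n}{3^n}\,\theta_\nu(0,r)\,\nu(B).$$
Averaging over $s\in(2r,3r)$, we find that
$\theta_\nu(0,r)\,\nu(B)\lesssim\frac1r\int_A|v|^2\,dy$. Together with \eqref{equpper}, this
proves the lemma.
\end{proof}

\begin{proof}[Proof of Main Proposition \ref{propo2}]
For $z\in\supp\nu$ we have $\nu(B(z,r))>0$, so we may divide by this quantity in Lemma
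\ref{lemball}. Integrating in $z$ and using Fubini, for each $r>0$ we get
$$\int\beta_{2,\nu}(z,r)^2\,\theta_\nu(z,r)\,d\nu(z)
\lesssim\int e(x,r)\,\bigg(\int_{B(x,r)}\frac{d\nu(z)}{\nu(B(z,r))}\bigg)\,d\nu(x).$$
The inner integral is bounded by a dimensional constant, without any doubling assumption on
$\nu$. To see this, cover $B(x,r)$ by $N=N(n)$ open balls $B_i$ of radius $r/2$. If $z\in B_i$,
then $B_i\subset B(z,r)$, and hence
$$\int_{B(x,r)}\frac{d\nu(z)}{\nu(B(z,r))}
\leq\sum_{i:\,\nu(B_i)>0}\int_{B_i}\frac{d\nu(z)}{\nu(B_i)}\leq N.$$
Consequently,
$$\int\beta_{2,\nu}(z,r)^2\,\theta_\nu(z,r)\,d\nu(z)\lesssim\int e(x,r)\,d\nu(x).$$
The proposition follows by integrating with respect to $dr/r$ and applying \eqref{eqscales}.
\end{proof}

% *****************************************************************************

\begin{thebibliography}{NToV}

\bibitem[AT]{AT} J. Azzam and X. Tolsa. {\em Characterization of $n$-rectifiability in terms
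of Jones' square function: Part II.} Geom. Funct. Anal. 25 (2015), no. 5, 1371--1412.

\bibitem[DS]{DS} G. David and S. Semmes. {\em Singular integrals and rectifiable sets in
$\R^n$: Beyond Lipschitz graphs.} Ast\'erisque No. 193 (1991).

\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa. {\em The measures with $L^2$-bounded Riesz
transform and the Painlev\'e problem.} arXiv preprint (February 2024).

\bibitem[EE]{EE} N. Edelen and M. Engelstein. {\em Quantitative stratification for some
free-boundary problems.} Trans. Amer. Math. Soc. 371 (2019), 2043--2072.

\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov, and A. Volberg. {\em The $s$-Riesz transform of an
$s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$.} J. Anal. Math. 122 (2014), 1--23.

\bibitem[Fa]{Fa} H. M. Farag. {\em The Riesz kernels do not give rise to higher dimensional
analogues of the Menger--Melnikov curvature.} Publ. Mat. 43 (1999), 251--260.

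\bibitem[Gi]{Gi} D. Girela-Sarri\'on. {\em Geometric conditions for the $L^2$-boundedness of
singular integral operators with odd kernels with respect to measures with polynomial growth
in $\R^d$.} J. Anal. Math. 137 (2019), no. 1, 339--372.

\bibitem[MaV]{MaV} P. Mattila and J. Verdera. {\em Convergence of singular integrals with
general measures.} J. Eur. Math. Soc. 11 (2009), no. 2, 257--271.

\bibitem[Me]{Me} M. S. Melnikov. {\em Analytic capacity: discrete approach and curvature of a
measure.} Sbornik: Mathematics 186 (1995), no. 6, 827--846.

\bibitem[MV]{MV} M. S. Melnikov and J. Verdera. {\em A geometric proof of the $L^2$ boundedness
of the Cauchy integral on Lipschitz graphs.} Internat. Math. Res. Notices (1995), 325--331.

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa, and A. Volberg. {\em On the uniform rectifiability
of AD-regular measures with bounded Riesz transform operator: the case of codimension 1.}
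Acta Math. 213 (2014), no. 2, 237--321.

\bibitem[NV]{NV} A. Naber and D. Valtorta. {\em Rectifiable-Reifenberg and the regularity of
stationary and minimizing harmonic maps.} Ann. of Math. 185 (2017), 131--227.

\bibitem[Op]{Op} OpenAI. {\em Riesz transforms and uniform rectifiability in higher
codimension.} Preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem[To]{To} X. Tolsa. {\em Interactions between quantitative rectifiability, singular
integrals, and boundary value problems for harmonic functions.} arXiv:2607.16457 (2026).

\bibitem[Ve]{Ve} B. Velichkov. {\em Regularity of the one-phase free boundaries.} Lecture
Notes of the Unione Matematica Italiana, vol. 28, Springer, Cham, 2023.

\bibitem[We]{We} G. S. Weiss. {\em Partial regularity for weak solutions of an elliptic free
boundary problem.} Comm. Partial Differential Equations 23 (1998), 439--455.

\end{thebibliography}

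\end{document}
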